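\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newcounter{thmcount}
\newtheorem{theorem}[thmcount]{Theorem}
\newtheorem{proposition}[thmcount]{Proposition}
\newtheorem{lemma}[thmcount]{Lemma}
\newtheorem{corollary}[thmcount]{Corollary}

\def\O{{\mathcal O}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\triv{{\mathbf 1}}
\def\la{\langle}
\def\ra{\rangle}
\let\iso\cong
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

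\title[Root numbers and 2-parity in quadratic extensions]
{Root numbers of abelian varieties and 2-parity in quadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11G40, 11F80}

\begin{abstract}
The 2-parity conjecture says that the global root number of an abelian
variety gives the parity of its $2^\infty$-Selmer rank. We prove it for every
abelian variety over every quadratic extension of its ground number field,
and more generally for all twists by even-dimensional orthogonal
representations of 2-groups. The proof rests on a formula for local root
numbers in terms of Galois cohomology modulo 2. It extends the
Kramer--Tunnell formula to abelian varieties of any dimension and any
reduction type, residue characteristic 2 included.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$. The product
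$w(A/K)=\prod_v w(A/K_v)$ of its local root numbers is the expected sign in
the functional equation of $L(A/K,s)$, so it should give the parity of the
rank of $A(K)$. The version for Selmer groups is the $p$-parity conjecture,
$$
  (-1)^{\rk_p(A/K)}=w(A/K),
$$
where $\rk_p$ is the corank of the $p^\infty$-Selmer group. The usual approach
is to write the left-hand side as a product of local terms and compare them
with the local root numbers. The main obstacle for $p=2$ comes from the places
above 2, where root numbers are hard to describe even for elliptic
curves~\cite{DD08}.

For an elliptic curve over a quadratic extension $L/K$, the local terms were
found by Kramer \cite{Kra}. Kramer and Tunnell \cite{KT} conjectured their
relation to root numbers and proved it in odd residue characteristic.
T.~and V.~Dokchitser \cite{DD11} completed the proof at 2, and so obtained the
2-parity conjecture over $L$ for all elliptic curves over $K$. In higher
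dimension, Morgan found local terms for principally polarised varieties
\cite{Mor19} and conjectured a Kramer--Tunnell formula for hyperelliptic
Jacobians \cite{Mor23}. He proved 2-parity over $L$ for those that are
semistable at the odd ramified primes and have good reduction at the non-split
primes above 2, with further conditions if these ramify. Other results in
higher dimension require an isogeny and local hypotheses \cite{CFKS}, or
concern semistable surfaces \cite{DM,G2}.

In this paper we treat all abelian varieties. For a self-dual Artin
representation $\rho$ of $G_K$, put
$\rk_2(A,\rho)=\dim H^1_f(K,V_2A\otimes\rho)$. This is the multiplicity of
$\rho$ in the $2^\infty$-Selmer group over a field through which $\rho$
factors. Let $w(A,\rho)$ be the twisted root number.

\begin{theorem}\label{main}
Let $A$ be an abelian variety over a number field $K$. Let $\rho$ and $\tau$
be orthogonal Artin representations of $G_K$, where $\tau$ has even dimension
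and its image is a $2$-group. Then
$$
  (-1)^{\rk_2(A,\rho\otimes\tau)}=w(A,\rho\otimes\tau).
$$
In particular, the $2$-parity conjecture holds for $A$ over every quadratic
extension of $K$.
\end{theorem}

For example, every abelian variety over $\Q$ satisfies the conjecture over
every CM field and every Galois field of even degree. Nothing is assumed about
the Tate--Shafarevich group. We do not prove the conjecture for $A$ over $K$
itself, but the theorem shows that it holds for all quadratic twists of $A$ as
soon as it holds for one. We also obtain an analogue for $p=2$ of the theorem
of Mazur and Rubin \cite{MR} on large Selmer ranks.

\begin{corollary}\label{growth}
Let $L/K$ be quadratic, and let $F/L$ be an abelian $2$-extension with $F/K$
Galois and generalised dihedral. Suppose that every prime of $K$ of bad
reduction either splits in $L$, or lies below a prime of $L$ that splits
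completely in $F$. If $w(A/L)=-1$, then $\rk_2(A/F)\ge[F:L]$.
\end{corollary}

The underlying local result is Theorem \ref{local}, which applies to all
abelian varieties. Its simplest case is the following.

\begin{corollary}\label{ktcor}
Let $L/K$ be a quadratic extension of local fields of characteristic zero, and
$A/K$ a principally polarised abelian variety. Suppose that $A[2]$ has a
$G_K$-invariant quadratic form refining the Weil pairing. Let
$\Delta\in K^*/K^{*2}$ correspond to the character
$g\mapsto(-1)^{\dim(g-1)A[2]}$. Then
$$
  w(A/L)=(\Delta,L/K)\,(-1)^{\dim A(K)/N_{L/K}A(L)}.
$$
\end{corollary}

For elliptic curves this is the Kramer--Tunnell formula. By the
global-to-local theorem of \cite{Mor23}, Theorem \ref{main} also proves
Morgan's conjecture for every hyperelliptic curve over a number field, at
every place.

Sections \ref{ssign} and \ref{sglobal} express the Selmer parity through local
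signs. We use quadratic forms on Galois cohomology as in \cite{PR,KMR}; that
the Cassels--Tate pairing simplifies in a quadratic extension was observed by
Morgan and Smith \cite{Mor19,MS}. The signs are computed for reducible
representations in \S\ref{sred} and for monomial ones in \S\ref{smon}, the
latter by a global argument modelled on \cite{DD11}. In odd residue
characteristic this suffices. At 2 the sign appears to depend on the Hodge
filtration, and the main point is to show that it does not
(\S\S\ref{stwo}--\ref{sdet}). For this we trivialise the determinant of the
cohomology of $(\varphi,\Gamma)$-modules in families, using the boundary of
weight space. The construction is suggested by Kato's local
$\epsilon$-conjecture and Nakamura's work on it \cite{Nak}, which were applied
to parity in rank two in \cite{BKNO}. We do not assume that conjecture.

\section{Notation}

Below, $K$ is a number field or a local field of characteristic zero.
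Coefficients lie in a finite extension $E$ of $\Q_2$, which we enlarge without
comment, and we fix an isomorphism $\bar\Q_2\iso\C$. A representation $V$ of
$G_K$ is \emph{symplectic} if it comes with a perfect alternating equivariant
pairing $\la\,,\ra:V\times V\to E(1)$. Any two such pairings on $V$ are
isomorphic over $\bar\Q_2$, because they differ by a self-adjoint
automorphism, which has a self-adjoint square root.

The following symbols are used throughout.

\smallskip
\begin{tabular}{ll}
 $\O,\varpi,k$ & ring of integers, uniformiser and residue field of $E$\cr
 $V$ & symplectic representation of dimension $2n$\cr
 $T$, $M$ & self-dual $G_K$-stable lattice in $V$, and $M=T/\varpi T$\cr
 $U^*$ & $=U^\vee(1)$\cr
 $\Hyp(U)$ & $=U\oplus U^*$; such representations are called hyperbolic\cr
 $L$, $\eta$ & quadratic \'etale $K$-algebra and its character\cr
 $\theta$ & character of $L^*$ (resp. the id\`ele class group of $L$) of\cr
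          & 2-power order, trivial on $K^*$ (resp. the id\`eles of $K$)\cr
 $\tau$ & $=\Ind_L^K\theta$, with its standard lattice\cr
 $U_\tau$ & $=U\otimes\tau$\cr
 $h^i(U)$ & $=\dim H^i(K,U)$\cr
 $m_K$ & $[K:\Q_2]$ for 2-adic $K$, and $0$ for other local fields\cr
 $W(V)$ & Weil--Deligne representation of $V$ (Fontaine's if $m_K>0$)\cr
 $w(V,\tau)$ & $=w(V_\tau)\,\eta(-1)^n$, for $K$ local\cr
\end{tabular}

\smallskip
The representations $\tau$ are exactly the 2-dimensional orthogonal ones whose
image is a finite 2-group. Modulo $\varpi$, $\tau$ is the permutation
representation attached to $L$. If $L$ is a field and $\theta=1$, then
$w(V,\tau)=w(V/L)$. For archimedean $K$ we have $w(V_\tau)=1$.

Let $K$ be non-archimedean. We call $V$ \emph{good} if $W(V)$ is semisimple
with trivial monodromy, no Frobenius eigenvalue on it is a root of unity, and,
when $m_K>0$, $V$ is potentially crystalline with Hodge--Tate weights in
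$\{0,1\}$. (Here $E(1)$ has weight 1.) We call $V$ \emph{admissible} if it is
de Rham when $m_K>0$ and has a stable isotropic subspace $V_1$ such that
$V_0=V_1^\perp/V_1$ is good, $J=V/V_1^\perp$ is an Artin representation, and
the monodromy operator factors through an isomorphism from $W(J)$ to
$W(V_1)(-1)$.

By Raynaud's uniformisation, $V_2A\otimes\rho$ is admissible for every abelian
variety $A$ and orthogonal $\rho$, and its Weil--Deligne representation is the
one that defines $w(A,\rho)$ (see \cite{Noo} for 2-adic $K$). For admissible
$V$ we have $H^0(K,V_\tau)=0$. Also $H^1(K,V_\tau)=0$ if $m_K=0$, and
$H^1_f(K,V_\tau)=H^1_e(K,V_\tau)$ otherwise. The determinant formula and the
formula for special representations (cf.~\cite{Sab}) give
\begin{gather}
  w(V,\tau)=1\quad\text{if $\eta=1$ or $W(V)$ is hyperbolic},\label{whyp}\\
  w(V,\tau)=w(V_0,\tau)\,(-1)^{h^0(J_\tau)}.\label{wtoric}
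\end{gather}

We call $T$ \emph{quadratic} if $M$ has a $G_K$-invariant quadratic form $q$
with polar form $\la\,,\ra$. Then $g\mapsto\dim(g-1)M \bmod 2$ is a character,
the Dickson invariant, and we write $\Delta_T\in K^*/K^{*2}$ for its class.
The next lemma supplies such lattices.

\begin{lemma}\label{lattice}
{\rm(a)} One can choose $T$ with $M=\Hyp(M_1)\perp M_0$, where $M_1$ is
semisimple and $M_0$ is an orthogonal sum of distinct, non-trivial, absolutely
irreducible modules.

{\rm(b)} Suppose that $M$ is semisimple and the image $G$ of $G_K$ on $M$ has
a normal $2$-complement. Then $T$ is quadratic. If $K$ is a number field, then
$H^1(K,M)$ and $H^1(K,M_\tau)$ have no non-zero everywhere locally trivial
classes. If $K$ is local, the condition on $G$ is automatic.
\end{lemma}

\begin{proof}
(a) Take a stable lattice $T_1$, maximal among those contained in their dual
$T_1^\#$. Then $\varpi T_1^\#\subset T_1$. Indeed, if $a\ge2$ were minimal
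with $\varpi^aT_1^\#\subset T_1$, then $T_1+\varpi^{a-1}T_1^\#$ would
contradict maximality. So $T_1+\sqrt\varpi\,T_1^\#$ is self-dual.

Choose a maximal flag of stable isotropic subspaces in its reduction over
$\bar k$, and lift a symplectic basis adapted to the flag. Rescaling the
graded pieces by successive powers of an element of small positive valuation
replaces the reduction by its associated graded module. The middle piece $M_0$
has no non-zero stable isotropic subspace, so it is an orthogonal sum of
irreducibles. They are non-trivial since lines are isotropic, and distinct
since two equal ones would contain an isotropic diagonal.

(b) Let $G'$ be the normal 2-complement, so $M=M^{G'}\perp[M,G']$. The first
summand is a semisimple module for a 2-group, so $G$ acts trivially on it. The
second summand and its Frobenius twist have no $G$-cohomology. Quadratic
refinements form a torsor under the Frobenius twist of the dual, so there is
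an invariant one.

By Chebotarev's theorem, a locally trivial class comes from
$H^1(G,M)=\mathrm{Hom}(G,M^{G'})$, and then it vanishes. The same argument
applies to $H^1(K,M_\tau)=H^1(L,M)$. Finally, for local $K$ the group $G$ is
an extension of a metacyclic group by a group of odd order.
\end{proof}

\section{The local sign}\label{ssign}

A \emph{Lagrangian} in a non-degenerate quadratic space is a subspace which is
its own annihilator and on which the form vanishes. Put
$$
  d(\Lambda,\Lambda')=\dim\Lambda/(\Lambda\cap\Lambda')\bmod 2 .
$$
In any characteristic, Lagrangians fall into at most two families, and
$d(\Lambda,\Lambda')+d(\Lambda',\Lambda'')=d(\Lambda,\Lambda'')$
(see \cite{KMR}, \S2). For two Lagrangian direct summands of a non-degenerate
quadratic module over a local ring, $d$ is the same on all fibres.

\subsection*{The quadratic form}
Let $R$ be a complete noetherian local $\O$-algebra with residue field $k$,
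and for the moment let $T$ be a free symplectic representation over $R$. Write
$T_\tau=T\oplus T$, where $g$ interchanges the summands if $\eta(g)=-1$. For
$x=(a,b)$ and $x'=(a',b')$ put
$$
  \beta(x,x')=\la a,b'\ra,\qquad
  c_g(x)=\begin{cases}0,&\eta(g)=1,\cr -g\la a,b\ra,&\eta(g)=-1.\end{cases}
$$
The symplectic form on $T_\tau$ is $\beta(x,x')-\beta(x',x)$, and
$$
  c_g(x+x')-c_g(x)-c_g(x')=\beta(gx,gx')-g\beta(x,x').
$$
The rule $g(t,x)=(gt+c_g(x),gx)$ is an action of $G_K$ on the central
extension of $T_\tau$ by $R(1)$ with cocycle $\beta$. Its connecting map
$H^1(K,T_\tau)\to H^2(K,R(1))$ is induced by the quadratic map on cochains
$$
  \kappa(x)(g,h)=\beta(x_g,gx_h)+c_g(x_h).
$$
For cocycles $x$ and $y$, expanding gives
\begin{equation}\label{polar}
  \kappa(x+y)-\kappa(x)-\kappa(y)=y\cup x-\partial u,\qquad
  u(g)=\beta(x_g,y_g).
\end{equation}
This remains true if $x$ is a cocycle with values in $U_\tau$, for a stable
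isotropic $U\subset T$, and $y$ is only a cocycle modulo $U_\tau$.

Let $K$ be local and put $Q=\inv\circ\,\kappa$. By \eqref{polar} and Tate
duality, $Q$ is a non-degenerate quadratic form on $H^1(K,M_\tau)$ and, when
$R=\O$, on $H^1(K,V_\tau)$. For a Lagrangian $\Lambda\subset H^1(K,V_\tau)$,
let $\bar\Lambda\subset H^1(K,M_\tau)$ be the reduction of its preimage in
$H^1(K,T_\tau)$. For archimedean $K$ this is the image of $H^1(K,T_\tau)$,
which is Lagrangian by duality and because $H^2(K,\O(1))=0$.

Now let $K$ be non-archimedean. A \emph{model} is a complex $P$ of finite free
$R$-modules in degrees $0,1,2$, with a quasi-isomorphism to the continuous
cochains of $T_\tau$. Models exist and are compatible with change of $R$.
There is a minimal one, whose differentials vanish over $k$.

The quotient of $C^2(G_K,\Z_2(1))$ by the coboundaries is an extension of a
torsion-free module by $H^2(K,\Z_2(1))=\Z_2$, so it splits. Hence $\inv$
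extends to a linear functional on all 2-cochains that kills coboundaries.
Extend it to $R$ and compose it with $\kappa$. This gives a quadratic form
$Q_P$ on $P^1$, which induces $Q$ on the cohomology of every fibre. Call $P$
\emph{balanced} if $Q_P$ is non-degenerate and $\rk P^0=\rk P^2$. The minimal
model is balanced, by duality for $M_\tau$.

\begin{lemma}\label{model}
Let $P$ be a balanced model. On a fibre of $P$ over $k$, or over a finite
extension of $E$, the space $\Lambda^P$ of cocycles lifting a Lagrangian
$\Lambda\subset H^1$ is Lagrangian for $Q_P$, and
$d(\Lambda^P,\Lambda'^P)=d(\Lambda,\Lambda')$.

If $R=\O$ and $\Lambda\subset H^1(K,V_\tau)$, then $\bar\Lambda$ is Lagrangian
and $\Lambda^P\cap P^1$ reduces to $\bar\Lambda^P$. In particular
$d(\bar\Lambda,\bar\Lambda')=d(\Lambda,\Lambda')$.
\end{lemma}

\begin{proof}
On a fibre, the coboundaries $B^1$ are orthogonal to the cocycles $Z^1$. As
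$h^0=h^2$ and $\rk P^0=\rk P^2$, the dimension of $B^1$ is the codimension of
$Z^1$. So $Z^1=(B^1)^\perp$, which gives the first statement.

For the second, $\Lambda^P\cap P^1$ is a Lagrangian direct summand, and
consists of the integral cocycles whose class maps to $\Lambda$. Its reduction
is a Lagrangian inside $Z^1$. So it contains $B^1$, and its image in $H^1$ is
$\bar\Lambda$.
\end{proof}

\subsection*{The sign}
Let $K$ be any local field and $T$ a quadratic lattice in $V$, with $V$
admissible if $K$ is non-archimedean. From the exact sequence
\begin{equation}\label{diag}
  0\to M\to M_\tau\to M\to0
\end{equation}
we get the subspace
$$
  X=\mathrm{im}\bigl(H^1(K,M)\to H^1(K,M_\tau)\bigr)
   =\ker\bigl(H^1(K,M_\tau)\to H^1(K,M)\bigr).
$$
The two maps are dual, so $X=X^\perp$. For a cocycle $a$ in $M$ we have
$\kappa((a,a))(g,h)=\la a_g,ga_h\ra$, which is the coboundary of $q(a_g)$. So
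$X$ is Lagrangian. From now on $\Lambda$ denotes $H^1_f(K,V_\tau)$, which is
Lagrangian by \cite{BK}. Define
$$
  s(T,\tau)=(\Delta_T,L/K)\,(-1)^{\frac12h^1(M)+d(\bar\Lambda,X)},\qquad
  \lambda(T,\tau)=s(T,\tau)\,w(V,\tau).
$$
Here $\frac12h^1(M)=h^0(M)+nm_K$ for non-archimedean $K$. These signs do not
change when $E$ is enlarged.

\begin{theorem}\label{local}
We have $w(V,\tau)=s(T,\tau)$; that is, $\lambda(T,\tau)=1$.
\end{theorem}

The proof is completed in \S\ref{sgeneral}. We begin with the easy cases.

\begin{lemma}\label{easy}
{\rm(a)} The sign $\lambda$ is multiplicative in orthogonal sums.

{\rm(b)} For $K'/K$ finite and non-archimedean,
$\lambda(\Ind_{K'}^KT',\tau)=\lambda(T',\tau|_{G_{K'}})$.

{\rm(c)} If $K$ is archimedean or $\eta=1$, then $\lambda(T,\tau)=1$.
\end{lemma}

\begin{proof}
Part (a) is clear.

(b) Shapiro's lemma matches up $\bar\Lambda$, $X$ and $h^1(M)$. The Dickson
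invariant of the induced module is the transfer of the original one, so
$\Delta_{\Ind T'}=N_{K'/K}\Delta_{T'}$. Symplectic root numbers are inductive
in dimensions divisible by 4, and $\eta(N_{K'/K}(-1))=\eta(-1)^{[K':K]}$.

(c) Suppose $\eta=1$. Then $H^1(K,M_\tau)=H^1(K,M)^2$, with $X$ the diagonal
and $\bar\Lambda=\Lambda_1\oplus\Lambda_1^\perp$. We claim that
$\dim\Lambda_1=\frac12h^1(M)$. For archimedean $K$ this holds because
$\theta=\theta^{-1}$. Otherwise $H^1_f(K,T\otimes\theta)$ is saturated, has
rank $nm_K$, and has $h^0(M)$ cyclic torsion factors. Since $Q$ vanishes on
$X$, the cup product on $H^1(K,M)$ is alternating. Therefore
$\bar\Lambda\cap X\iso\Lambda_1\cap\Lambda_1^\perp$ has even codimension in
$\Lambda_1$, and $s=1=w$.

It remains to take $L/K=\C/\R$. Then $H^1(K,M_\tau)=0$. If $r$ is the rank of
$c-1$ on $M$, with $c$ complex conjugation, then $\frac12h^1(M)=n-r$ and
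$(\Delta_T,L/K)=(-1)^r$. So $s=(-1)^n=w$.
\end{proof}

\section{The parity of the Selmer rank}\label{sglobal}

\begin{proposition}\label{global}
Let $K$ be a number field. Let $V$ be almost everywhere unramified and
admissible at all finite places, and let $T$ satisfy the hypotheses of
Lemma~{\rm\ref{lattice}(b)}. Then
$$
  (-1)^{\dim H^1_f(K,V_\tau)}\,w(V_\tau)
   =\prod\nolimits_v\lambda(T|_{G_{K_v}},\tau).
$$
\end{proposition}

\begin{proof}
Let $S$ be a finite set of places containing those above $2\infty$ and those
where $V$ or $\tau$ ramifies. By Lemma \ref{lattice}(b), for $S$ large both
$H^1(G_S,M)$ and $H^1(G_S,M_\tau)$ inject into the sum of the local groups at
$S$. By Poitou--Tate duality so does $H^2(G_S,M_\tau)$.

The quadratic space $\bigoplus_{v\in S}H^1(K_v,M_\tau)$ contains the
Lagrangians $\bar\Lambda=\bigoplus\bar\Lambda_v$ and $X=\bigoplus X_v$. By
duality and reciprocity, $Z=H^1(G_S,M_\tau)$ is a third one. By \eqref{diag}
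and the injectivity for $M$, the space $Z\cap X$ is the image of $H^1(G_S,M)$.
So its dimension is
$$
  \dim H^1(G_S,M)-2h^0(M)+h^0(M_\tau).
$$
By duality, $\dim H^1(G_S,M)=\frac12\sum_{v\in S}\dim H^1(K_v,M)$. Hence
\begin{equation}\label{modtwo}
  \dim(Z\cap\bar\Lambda)-h^0(M_\tau)\equiv
  \sum_{v\in S}\bigl(\tfrac12\dim H^1(K_v,M)+d(\bar\Lambda_v,X_v)\bigr)\pmod2 .
\end{equation}
The symbols $(\Delta_T,L_v/K_v)$ and $\eta_v(-1)$ satisfy the product formula.
So it suffices to show that the left-hand side of \eqref{modtwo} has the
parity of $\dim H^1_f(K,V_\tau)$. We use the Cassels--Tate filtration, as in
\cite{How}, \S1.4.

Let $\Sel_j\subset H^1(G_S,T_\tau/\varpi^j)$ be the Selmer group whose local
conditions are the images of the $H^1_f(K_v,T_\tau)$. These are also the
preimages of the images of $H^1_f(K_v,V_\tau)$ in $H^1(K_v,V_\tau/T_\tau)$. So
they pull back to one another under the inclusions
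$\iota:T_\tau/\varpi^i\to T_\tau/\varpi^j$. In particular the kernel of
$\Sel_j\to\Sel_1$, $x\mapsto\bar x$, is $\iota(\Sel_{j-1})$.

Let $F_j$ be the image of this map. Then $F_1=Z\cap\bar\Lambda$. For large
$j$, $F_j$ is the image of $H^1_f(K,T_\tau)$, which has dimension
$\dim H^1_f(K,V_\tau)+h^0(M_\tau)$. We show that each $F_j/F_{j+1}$ has even
dimension.

A class $x\in\Sel_j$ lifts locally modulo $\varpi^{j+1}$. By the injectivity
for $H^2$, it lifts to some $\tilde x\in H^1(G_S,T_\tau/\varpi^{j+1})$. Write
$\tilde x_v=y_v+\iota z_v$, where $y_v$ satisfies the local condition and
$z_v\in H^1(K_v,M_\tau)$. Then $z=(z_v)$ is well defined modulo
$Z+\bar\Lambda=F_1^\perp$, and it lies in $Z+\bar\Lambda$ exactly when $x$
lifts to $\Sel_{j+1}$. So
$$
  B_j(x,x')=\sum\nolimits_v\inv_v(z_v\cup x'_v)
$$
is a pairing $\Sel_j\times F_1\to k$ whose left kernel is the image of
$\Sel_{j+1}$. It satisfies $B_j(\iota x,x')=B_{j-1}(x,x')$. Now $Q(y_v)=0$,
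and $Q(\iota z_v)=0$ because $2j\ge j+1$. Reciprocity gives
$$
  0=\sum\nolimits_vQ(\tilde x_v)=\varpi^jB_j(x,\bar x)
  \quad\text{in }\O/\varpi^{j+1}.
$$

Suppose inductively that $B_{j-1}$ has right kernel $F_j$, with $B_0=0$. Then
$B_j$ descends to an alternating form on $F_j$. A class $\bar x$ is in its
kernel if and only if $B_j(x,\cdot)=B_{j-1}(x'',\cdot)$ for some $x''$. This
says that $x-\iota x''$ lifts to $\Sel_{j+1}$, so the kernel is $F_{j+1}$.
Thus $F_j/F_{j+1}$ has even dimension. The right kernel of $B_j$ lies in
$F_j$, so it is $F_{j+1}$, and the induction continues.
\end{proof}

\section{Reducible representations}\label{sred}

In this section $K$ is non-archimedean.

\begin{proposition}\label{red}
Suppose that $V$ is admissible and has a stable Lagrangian subspace $U$. Let
$\mu$ be the dimension of the space of Weil-invariant vectors in
$W(U^*_\tau)$ that are killed by the monodromy operator. Then
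$s(T,\tau)=(-1)^\mu$ for every quadratic lattice $T$.
\end{proposition}

\begin{proof}
Let $\bar U\subset M$ be the reduction of $U\cap T$. We identify $V/U=U^*$ and
$M/\bar U=\bar U^*$. Let $Y\subset H^1(K,V_\tau)$ and
$Y_0\subset H^1(K,M_\tau)$ be the images of $H^1(K,U_\tau)$ and
$H^1(K,\bar U_\tau)$. Both are Lagrangian. We prove the congruences
\begin{align}
  d(\Lambda,Y)&\equiv\mu+h^0(U^*_\tau),\label{d1}\\
  d(\bar Y,Y_0)&\equiv h^0(U^*_\tau)+h^0(\bar U^*_\tau),\label{d2}\\
  d(Y_0,X)&\equiv\tfrac12h^1(M)+h^0(\bar U^*_\tau)+\varepsilon,\label{d3}
\end{align}
where $(-1)^\varepsilon=(\Delta_T,L/K)$. By Lemma \ref{model}, their sum is
the assertion.

For \eqref{d1} with $m_K=0$, we have $\Lambda=Y=0$ and $\mu=h^0(U^*_\tau)$. If
$m_K>0$, then $\Lambda/(\Lambda\cap Y)$ is the image of $H^1_e(K,V_\tau)$ in
$H^1(K,U^*_\tau)$. The map on tangent spaces is surjective, so this image is
$H^1_e(K,U^*_\tau)$. By \cite{BK} its dimension is
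$\dim t(U^*_\tau)-\mu+h^0(U^*_\tau)$. The tangent space $t(U^*_\tau)$ has
twice the dimension of $t(U^*)$, and \eqref{d1} follows.

For \eqref{d2}, build a model $P$ as an extension of the minimal complex $P''$
for $(T/U\cap T)_\tau$ by the minimal complex $P'$ for $(U\cap T)_\tau$. Then
$\rk P^0=\rk P^2$, and $Q_P$ vanishes on $P'^1$. By the remark after
\eqref{polar}, the induced pairing of $P'^1$ with $P''^1$ is the Tate pairing
modulo $\varpi$. So $P$ is balanced and $P'^1$ is Lagrangian. On the generic
fibre, $Y^P$ meets $P'^1$ in the cocycles of $P'$. Hence
$$
  d(Y^P,P'^1)\equiv\rk P'^2-h^2(U_\tau).
$$
In the same way $d(Y_0^P,P'^1)\equiv\rk P'^2-h^2(\bar U_\tau)$ on the special
fibre. Lemma \ref{model} and duality give \eqref{d2}.

For \eqref{d3}, note that $Y_0/(Y_0\cap X)$ is the image of
$$
  H^1(K,\bar U_\tau)\to H^1(K,\bar U)\to H^1(K,M).
$$
Let $I_1$ be the image of the first map and $I_2$ the kernel of the second.
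Then $I_1$ is the kernel of cup product with $\eta$. This map is dual to
$\eta\,\cup:H^0(K,\bar U^*)\to H^1(K,\bar U^*)$, which has rank
$2h^0(\bar U^*)-h^0(\bar U^*_\tau)$. So
$$
  \dim I_1\equiv h^1(\bar U)+h^0(\bar U^*_\tau).
$$
Next, $I_2$ is the image of the connecting map $\partial$ on
$H^0(K,\bar U^*)$. On this space consider the bilinear form
$\Phi(u,u')=\inv(\eta\cup\la\partial u,u'\ra)$. By duality
$I_1\cap I_2=\partial(\ker\Phi)$, so
$$
  \dim(I_1\cap I_2)=h^0(\bar U^*)-\rk\Phi-\bigl(h^0(M)-h^0(\bar U)\bigr).
$$
Since $h^1(\bar U)=h^0(\bar U)+h^0(\bar U^*)+nm_K$, we obtain \eqref{d3} with
$\rk\Phi$ in place of $\varepsilon$.

It remains to compute $\rk\Phi$ modulo 2. On $\bar U$ the form $q$ is
additive, so $q(a)=\la a,u_0\ra^2$ for a unique $u_0\in H^0(K,\bar U^*)$. If
$\tilde u\in M$ lifts $u$, the invariance of $q$ gives
$\la g\tilde u-\tilde u,\tilde u\ra=q(g\tilde u-\tilde u)$. Therefore
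$\Phi(u,u)=\Phi(u,u_0)^2$. It follows that $\Phi$ is symmetric and
$\Phi(u_0,u_0)\in\{0,1\}$. The form $\Phi(u+\Phi(u,u_0)u_0,u')$ is
alternating, and has rank $\rk\Phi$ or $\rk\Phi-1$ according as
$\Phi(u_0,u_0)$ is $0$ or $1$. So $\rk\Phi\equiv\Phi(u_0,u_0)$.

Finally, $g\mapsto\la\partial u_0(g),u_0\ra$ is the Dickson invariant. If
$u_0=0$, both vanish, because $G_K$ preserves the Lagrangian $\bar U$ of $q$.
Otherwise $\bar U_0=\ker(q|_{\bar U})$ has codimension one in $\bar U$, and
the Dickson invariant can be read off from the plane
$\bar U_0^\perp/\bar U_0$. There $g$ is trivial or a transvection according as
$\la\partial u_0(g),u_0\ra$ is $0$ or $1$. Thus $\Phi(u_0,u_0)=\varepsilon$.
\end{proof}

\begin{corollary}\label{redcor}
Let $V$ be admissible.

{\rm(a)} The sign $\lambda(T,\tau)$ does not depend on the quadratic lattice
$T$. We denote it by $\lambda(V,\tau)$.

{\rm(b)} $\lambda(V,\tau)=\lambda(V_0,\tau)$.

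{\rm(c)} If $V$ is good and has a stable Lagrangian, then $\lambda(V,\tau)=1$.
\end{corollary}

\begin{proof}
Write $V^-$ for $V$ with the pairing negated; this does not affect $s$.
For (a), apply the proposition to the diagonal in $V\oplus V^-$, with a
different lattice in each summand. Here $\mu=0$. For (b), apply it to the
diagonal copy of $V_1^\perp$ in $V\oplus V_0^-$. Then $U^*=V/V_1$ and
$\mu=h^0(J_\tau)$, which agrees with \eqref{wtoric}. In (c), $\mu=0$ and
\eqref{whyp} applies.
\end{proof}

\section{Monomial representations}\label{smon}

We need two results on a cuspidal Hilbert eigenform $\Pi$ of parallel weight 2
and trivial character over a totally real field $F$. Let $V_\Pi$ be its
symplectic 2-adic representation.

\begin{itemize}
\item[(H1)] Prescribe a quadratic character at finitely many places. If some
quadratic $\chi$ with these components has $w(\Pi\otimes\chi)=1$, then some
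such $\chi$ has $L(\Pi\otimes\chi,\frac12)\ne0$ (\cite{FH}, Thm.~B).
\item[(H2)] If $\Pi$ is supercuspidal at some finite place and
$L(\Pi,\frac12)\ne0$, then $H^1_f(F,V_\Pi)=0$. This is the theorem of
Kolyvagin and Logachev, in the generality provided by \cite{YZZ} and
\cite{Nek07}, Thm.~3.2; see \cite{Nek12}, Thm.~B. Forms with complex
multiplication are allowed.
\end{itemize}

If $S$ contains the infinite places and those where $\Pi$ ramifies, then
$w(\Pi\otimes\chi)=\prod_{v\in S}w(\Pi_v\otimes\chi_v)\chi_v(-1)$. Changing
$\chi$ at one real place changes this sign. So the condition in (H1) can be
met whenever one real place is left free.

\begin{proposition}\label{mon}
Let $K$ be non-archimedean, $K'/K$ a quadratic extension and $\xi$ a character
of $G_{K'}$. If $V=\Ind_{K'}^K\xi$ is symplectic and good, then
$\lambda(V,\tau)=1$.
\end{proposition}

\begin{proof}
Choose a totally real field $F$ with $F_v=K$, a CM extension $F'/F$ with
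$F'_v=K'$, and an odd place $u\ne v$ inert in $F'$. If $v\mid2$, the
Hodge--Tate weights of $\xi$ select one embedding from each conjugate pair
above $v$. In all cases choose a CM type of $F'$, extending this selection if
there is one.

There is a Hecke character $\Xi$ of $F'$ with this infinity type whose
automorphic induction $\Pi$ has trivial character, with $\Xi_v=W(\xi)$ and
$\Pi_u$ supercuspidal. Indeed, the condition on the character of $\Pi$
prescribes $\Xi$ on the id\`eles of $F$. In the quotient of the id\`ele class
group of $F'$ by these, the product of the local groups at $u$, $v$ and
$\infty$ embeds as a compact subgroup. So compatible characters at these
places extend. The representation $V_\Pi$ is good at all finite places and
restricts to $V$ at $v$. Its semisimplified reduction has cyclic or dihedral
image, so Proposition \ref{global} applies to it and to its twists.

Let $S$ consist of $u$, $v$, the places above $2\infty$ and those where
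$V_\Pi$ ramifies. At a place outside $S$, every quadratic twist of $V_\Pi$ has
a stable line. So $\lambda=1$ there for any $\tau$, by Corollary
\ref{redcor}(c).

First suppose $\theta=1$. By (H1) there are quadratic characters
$\chi_1,\chi_2$ with $L(\Pi\otimes\chi_i,\frac12)\ne0$, both trivial at the
finite places of $S\setminus\{v\}$, with $\chi_{1,v}=1$ and $\chi_{2,v}=\eta$.
Apply Proposition \ref{global} to $V_\Pi\otimes\chi_1$ and the twist
$\triv\oplus\chi_1\chi_2$. The left-hand side is 1 by (H2). The terms at
$S\setminus\{v\}$ are 1 by Lemma \ref{easy}(c). So the term at $v$ is 1, as
required.

This has a global consequence. Let $\Pi'$ be any CM form as in (H2), over any
totally real field, but with no condition on its $L$-value. Each local
component of $V_{\Pi'}$ is monomial or reducible. So by the case just proved
and Proposition \ref{global}, the Selmer rank of
$V_{\Pi'}\otimes(\triv\oplus\chi)$ has the parity given by its root number,
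for every quadratic $\chi$. Choosing $\chi$ by (H1) and using (H2), we get
\begin{equation}\label{cmparity}
  (-1)^{\dim H^1_f(V_{\Pi'})}=w(\Pi').
\end{equation}

Now let $\theta$ be arbitrary. By Lemma \ref{easy}(c) we may assume that $L$
is a field. Choose a CM extension $\tilde L\ne F'$ of $F$ with $\tilde L_v=L$
and $\tilde L_u=F'_u$, split at the other finite places of $S$. As above,
there is a finite order Hecke character $\tilde\theta$ of $\tilde L$, trivial
on the id\`eles of $F$, with $\tilde\theta_v=\theta$ and $\tilde\theta_u=1$.
Replace it by its 2-primary part, and put $\tilde\tau=\Ind\tilde\theta$.

Let $F^+$ be the maximal totally real subfield of $F'\tilde L$. Then
$$
  V_\Pi\otimes\tilde\tau=\Ind_{F^+}^FV_{\Pi'},
$$
where $\Pi'$ is induced from the product of the base changes of $\Xi$ and
$\tilde\theta$ to $F'\tilde L$. The place $u$ splits in $F^+$, so $\Pi'$ is
supercuspidal above $u$. By \eqref{cmparity}, the left-hand side of
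Proposition \ref{global} for $(V_\Pi,\tilde\tau)$ is 1. The term at $u$ is 1
by the first case, and the terms at $S\setminus\{u,v\}$ are 1 by Lemma
\ref{easy}(c). Hence $\lambda(V,\tau)=1$.
\end{proof}

\section{The general case}\label{sgeneral}

The remaining ingredient is the following statement, proved in \S\ref{stwo}.

\begin{proposition}\label{rigid}
Let $K$ be $2$-adic, and let $V$ and $V'$ be good. Suppose that they have
quadratic lattices with isomorphic symplectic reductions. Suppose also that
$W(V)=\Hyp(\sigma)$ and $W(V')=\Hyp(\sigma')$, where $\sigma$ and $\sigma'$
are isomorphic on inertia. Then $\lambda(V,\tau)=\lambda(V',\tau)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{easy} and Corollary \ref{redcor}, we may assume that $K$ is
non-archimedean and $V$ is good. By Proposition \ref{mon} and Lemma
\ref{easy}, we are free to add to $V$ representations
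\begin{equation}\label{pieces}
  \Ind_{K_1}^K\Ind_{K_2}^{K_1}\xi,\qquad[K_2:K_1]=2,
\end{equation}
with $\Ind_{K_2}^{K_1}\xi$ symplectic and good.

Let $\xi_0$ be a finite order character of $G_{K_2}$ whose induction to $K_1$
has trivial determinant. Then $W(\xi)=\xi_0|\cdot|^{1/2}$ for some such $\xi$.
This is clear if $m_K=0$. If $m_K>0$, we multiply this character of $K_2^*$ by
$\prod_{\varsigma\in\Sigma}\varsigma^{-1}$, where $\Sigma$ is any set
containing one of the two extensions to $K_2$ of each embedding
$K_1\to\bar\Q_2$. The product takes unit values, so it is a Galois character.

\emph{Step 1: we may assume that $W(V)$ is hyperbolic.}
The representation $W(V)\otimes|\cdot|^{-1/2}$ is the sum of a hyperbolic one
and of irreducible symplectic representations of the Weil group, which have
finite image. By Martinet's induction theorem (\cite{Mar}, III.5.1), the
latter are integral combinations of representations induced from
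$\chi\oplus\chi^{-1}$ and from 2-dimensional monomial symplectic
representations. Adding the corresponding terms \eqref{pieces} makes all
symplectic multiplicities even.

If $m_K=0$, then $V$ itself is now hyperbolic, and Corollary \ref{redcor}(c)
finishes the proof. So suppose from now on that $K$ is 2-adic.

\emph{Step 2: we may also assume that $M=\Hyp(M_1)$, with $M_1$ semisimple.}
Every irreducible $\bar k$-representation of $G_K$ is induced from a tame
character $\bar\xi$ of an unramified extension $K_2$. If it is self-dual and
non-trivial, then $\bar\xi$ is trivial on $K_1^*$ for a subfield $K_1$ of
index 2. Let $2^f$ be the order of the residue field of $K_1$. The tame
characters of $K_2^*/K_1^*$ form a cyclic group of order $2^f+1$.

Take $\xi_0$ unramified quadratic, so that $\xi$ is crystalline. Choose $f$
embeddings of $K_1$ that induce the $f$ different embeddings of its residue
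field. Changing the member of $\Sigma$ above the $i$-th one multiplies the
reduction of $\xi$ by $\zeta^{\pm2^i}$, for a fixed generator $\zeta$ of the
cyclic group. So varying $\Sigma$ produces $2^f$ consecutive powers of
$\zeta$. One of them is $\bar\xi$ or $\bar\xi^{-1}$, and these have the same
induction.

Thus each non-trivial self-dual irreducible is the reduction of a crystalline
representation \eqref{pieces}. The Weil representation of such a term is
unramified and symplectic, hence hyperbolic. Adding these terms makes all
non-trivial self-dual multiplicities even. Then $M_0=0$ in Lemma
\ref{lattice}(a).

\emph{Step 3.}
Every semisimple $\bar k$-representation is the semisimplified reduction of a
crystalline $U$ with $\Hyp(U)$ good. Indeed, by binary expansion every
character of the multiplicative group of a finite field of characteristic 2 is
a product of distinct embeddings. So every tame character of an unramified
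extension has a crystalline lift with weights in $\{0,1\}$. We induce these
lifts, and twist by an unramified character congruent to 1 to avoid roots of
unity.

Write $W(V)=\Hyp(\sigma)$. Let $U_\sigma$ be an unramified twist of an Artin
representation that agrees with $\sigma$ on inertia, chosen so that
$\Hyp(U_\sigma)$ is good. Let $U_1$ and $U_2$ be crystalline as above, with
the same semisimplified reductions as $U_\sigma$ and $M_1$ respectively. After
enlarging $E$, all three have lattices with semisimple reduction. Then
Proposition \ref{rigid} applies to
$$
  V\oplus\Hyp(U_1)\qquad\text{and}\qquad\Hyp(U_\sigma\oplus U_2).
$$
By Corollary \ref{redcor}(c), $\lambda(V,\tau)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An irreducible real representation of a 2-group is induced from a real one of
dimension at most 2 (see \cite{Ser}). If it is induced from a 1-dimensional
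representation of a proper subgroup, it is also induced from a 2-dimensional
one. Pairing off the 1-dimensional constituents, we see that $\tau$ is a sum
of inductions of 2-dimensional orthogonal representations. Both sides of the
theorem are inductive, so we may assume that $\dim\tau=2$.

Put $V=V_2A\otimes\rho$, and let $G$ be the image of $G_K$ on its reduction.
By Solomon's induction theorem, $\triv_G$ is an integral combination of the
$\Ind_H^G\triv$ with $H$ hyperelementary. So it suffices to prove the theorem
over the fixed fields of these subgroups. Hyperelementary groups and their
quotients have normal 2-complements. Now apply Lemma \ref{lattice},
Proposition \ref{global} and Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
Let $\theta$ be a character of $\Gal(F/L)$. The local factors $w(V_2A,\tau)$
do not depend on $\theta$. This is clear at infinite places and where $\theta$
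is locally trivial, and follows from \eqref{whyp} elsewhere. So
$w(A,\tau)=-1$, and every $\theta$ occurs in the Selmer group over $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ktcor}]
Take $T=T_2A$ and $\theta=1$. Then $\frac12h^1(M)=\dim A(K)/2A(K)$ and
$\bar\Lambda=A(L)/2A(L)$. Since $X$ is the kernel of corestriction,
$\bar\Lambda/(\bar\Lambda\cap X)\iso N_{L/K}A(L)/2A(K)$. Apply Theorem
\ref{local}.
\end{proof}

\section{Residue characteristic 2}\label{stwo}

We work with $(\varphi,\Gamma)$-modules over the Robba ring $\cR$ of $\Q_2$,
with variable $\pi$ and $t=\log(1+\pi)$, in families over reduced rigid
spaces. By \cite{KPX}, \S4.4, their cohomology is a perfect complex, commutes
with base change, and satisfies Tate duality and the Euler characteristic
formula. For families of Galois representations it agrees with Galois
cohomology (\cite{Pot}, Thm.~2.8).

If $D$ is a symplectic family with $H^0=0$ on all fibres, then $H^1(D)$ is a
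vector bundle with a non-degenerate symmetric form. A Lagrangian $\Lambda$ in
a fibre defines a basis
$$
  o(\Lambda)=f_1\wedge\dots\wedge f_m\wedge f_1^*\wedge\dots\wedge f_m^*
$$
of $\det H^1$, where the $f_i$ are a basis of $\Lambda$ and the $f_i^*$ are
dual to them. It has discriminant $\pm1$, and
$o(\Lambda')=(-1)^{d(\Lambda,\Lambda')}o(\Lambda)$. In \S\ref{sdet} we prove
the following.

\begin{proposition}\label{omega}
Let $D$ be a symplectic $(\varphi,\Gamma)$-module over a finite extension of
$\Q_2$ with $H^0(D)=0$, and $\Lambda\subset H^1(D)$ a Lagrangian. One can
attach to the pair a non-zero scalar $\omega(D,\Lambda)$, invariant under
isomorphism and extension of scalars, such that
\begin{enumerate}
\item $\omega(D,\Lambda')=(-1)^{d(\Lambda,\Lambda')}\omega(D,\Lambda)$;
\item $\omega(D_x,\Lambda_x)$ is constant in any connected family for which
$o(\Lambda_x)$ is an analytic section of $\det H^1$.
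\end{enumerate}
\end{proposition}

We also recall Berger's construction \cite{Ber}. A representation of the Weil
group of $\Q_2$, viewed as a $(\varphi,G_{\Q_2})$-module, gives a
$(\varphi,\Gamma)$-module $N$. Its completions at the zeros of $t$ are
obtained from $D_{\rm dR}(N)$ by extension of scalars. For a subspace
$\Fil\subset D_{\rm dR}(N)$ and $j\ge0$, let $N_j(\Fil)$ be the module between
$t^jN$ and $N$ that is spanned by $\Fil$ and $t^jN$ at each zero of $t$. This
makes sense in families in which $\Fil$ is a subbundle and the summands of $N$
vary by unramified twists. A potentially crystalline representation with
weights in $\{0,1\}$ has $(\varphi,\Gamma)$-module $N_1(\Fil^0)$.

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $D$ and $D'$ be the $(\varphi,\Gamma)$-modules of $\Ind_K^{\Q_2}V_\tau$
and $\Ind_K^{\Q_2}V'_\tau$. By Shapiro's lemma $H^1(D)=H^1(K,V_\tau)$, and
similarly for $D'$. Let $\Lambda$ and $\Lambda'$ be the subspaces $H^1_f$. We
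compare $\omega(D,\Lambda)$ with $\omega(D',\Lambda')$ along two different
families.

\emph{Deforming the Galois representation.}
Let $R$ be the framed deformation ring of $M$ with values in
$\mathrm{GSp}_{2n}$ and cyclotomic multiplier. As $\mathrm{Sp}_{2n}$ is simply
connected, $R$ is an $\O$-flat normal domain, by Pa\v sk\=unas and Quast
(\cite{PQ}, Thms.~1.1, 1.3 and \S1.2). So its rigid generic fibre is normal
and irreducible (\cite{Con}, Thm.~2.3.1). The Zariski open subset $\cX$ on
which $H^0(K,V_{x,\tau})=0$ is therefore connected. It contains points
corresponding to $V$ and $V'$.

Let $P$ be the minimal model for the universal deformation. Lift the
Lagrangian $X\subset P^1\otimes k$ to a Lagrangian direct summand
$\tilde X\subset P^1$. For $x\in\cX$, choose a Lagrangian $\Lambda_x$ in
$H^1(K,V_{x,\tau})$ with $d(\Lambda_x^P,\tilde X_x)=0$. On $\cX$ the
coboundaries form a subbundle $B^1\subset P^1$, and $H^1=(B^1)^\perp/B^1$.
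This gives an isomorphism $\det H^1\iso\det P^1$ that takes $o(\Lambda_x)$ to
$o(\tilde X_x)$, up to a fixed sign. So $o(\Lambda_x)$ is analytic, and
$\omega(D_x,\Lambda_x)$ is a constant $\omega_0$.

At the point $x$ corresponding to $V$, Lemma \ref{model} gives
$d(\Lambda,\Lambda_x)=d(\bar\Lambda,X)$, and likewise for $V'$. Thus
\begin{equation}\label{first}
  \omega(D,\Lambda)=(-1)^{d(\bar\Lambda,X)}\omega_0,\qquad
  \omega(D',\Lambda')=(-1)^{d(\bar\Lambda',X)}\omega_0.
\end{equation}

\emph{Deforming the filtration.}
Decompose $\Ind_K^{\Q_2}(\sigma\otimes\tau)=\bigoplus_i\sigma_i$ into
irreducibles. The corresponding representation for $\sigma'$ agrees with it on
inertia, so it is obtained by twisting each $\sigma_i$ by an unramified
character. Let $N$ be Berger's module for $\Hyp(\bigoplus_i\sigma_i)$, with
the $\sigma_i$ twisted by variable unramified characters. It is a family over
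a torus, and $N^*\iso tN$.

Let $\cY$ be the bundle of Lagrangian subspaces $\Fil\subset D_{\rm dR}(N)$
over the Zariski open subset where $H^0(N)=0$. It is smooth and connected, and
carries the symplectic family $\mathcal D=N_1(\Fil)$. By the uniqueness of
symplectic structures, both $D$ and $D'$ occur as fibres. Most fibres need not
come from Galois representations.

We have $H^0(N/\mathcal D)=D_{\rm dR}(N)/\Fil$, whose rank is half that of
$H^1(\mathcal D)$. The connecting map
$$
  \exp:H^0(N/\mathcal D)\to H^1(\mathcal D)
$$
is injective on every fibre, because $H^0(N)=0$. Its image is the kernel of
$H^1(\mathcal D)\to H^1(N)$. By duality, the annihilator of this kernel is the
image of $H^1(tN)$. Since $H^0(N/tN)\to H^0(N/\mathcal D)$ is surjective,
$\exp$ factors through $H^1(tN)$. So the image of $\exp$ is a Lagrangian
subbundle.

At $D$ and $D'$, its classes vanish after inverting $t$, so they lie in
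$H^1_e$. By dimension it equals $\Lambda$ and $\Lambda'$ there. Proposition
\ref{omega} now gives $\omega(D,\Lambda)=\omega(D',\Lambda')$.

Comparing with \eqref{first}, we get
$d(\bar\Lambda,X)=d(\bar\Lambda',X)$. The other terms in $s$ depend only on
$M$, and both root numbers are 1 by \eqref{whyp}.
\end{proof}

\section{Choosing a family of Lagrangians}\label{sdet}

It remains to prove Proposition \ref{omega}. For a $(\varphi,\Gamma)$-module
$D$ over a reduced affinoid algebra $\cA$, let $\Det(D)$ be the determinant of
its cohomology complex. Tate duality gives $\Det(D)\otimes\Det(D^*)\iso\cA$.
The signs in the standard isomorphisms of determinants will not matter.

\begin{lemma}\label{lemE}
Let $D$ and $D'$ have the same rank. To an isomorphism of
$(\varphi,\Gamma)$-modules $\alpha:\det D\to\det D'$ one can attach an
isomorphism $e(\alpha):\Det(D)\to\Det(D')$. It is compatible with base change
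and composition and, up to sign, with direct sums. It satisfies
$e(c\alpha)=c^{-1}e(\alpha)$ for $c\in\cA^*$, and $e(\det f)=\Det(f)$ for an
isomorphism $f:D\to D'$.
\end{lemma}

\begin{proof}
Identify $\Gamma=\Z_2^*$. Let $\gamma_m=\exp(2^m)=1+2^mu_m$ for $m\ge2$, so
that $\gamma_{m+1}=\gamma_m^2$ and $u_m\to1$. Let $\cW$ be the open unit disc
of characters $\chi$ of $\Gamma/\{\pm1\}$, with coordinate
$z=\chi(\gamma_2)-1$.

We use the following results of \cite{KPX} (Thm.~3.1.1, Prop.~4.3.8 and
\S4.4). The complex $\psi-1:D\to D$, in degrees 1 and 2, defines a perfect
complex on $\Sp\cA\times\cW$. It commutes with base change, and at $z=0$ it
computes the cohomology of $D$. Near the boundary of $\cW$ it is concentrated
in degree 1, and $1-\varphi$ identifies it with the vector bundle $\cG(D)$
attached to $D^{\psi=0}$. Let $\cL(D)$ be its determinant. Then $\cL(D)$
restricts to $\Det(D)$ at $z=0$, and to $(\det\cG(D))^{-1}$ near the boundary.

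\emph{The bundle $\cG(D)$.}
We recall its description from \cite{KPX}, \S3.1. Fix $r<1$ close to 1 and put
$I=[r,r^{1/2}]$. Let $\O_I$ be the ring of functions on
$\Sp\cA\times\{|\pi|\in I\}$, and let $D^I$ be the finite projective
$\O_I$-module given by $D$. The map $x\mapsto(1+\pi)\varphi^m(x)$ carries the
operator
$$
  \vartheta_m=(1+\pi)^{u_m}\gamma_m-1
$$
on $D^I$ to $\gamma_m-1$. As $m\to\infty$, $\gamma_m\to1$ in the operator norm
on $D^I$, so $\vartheta_m\to\pi$. For large $m$ we can therefore substitute
$\vartheta_m$ in any $f\in\O_I$, and
$$
  \|f(\vartheta_m)-f(\pi)\|\le\epsilon_m|f|,\qquad\epsilon_m\to0.
$$
This defines a second $\O_I$-module structure $D^I_m$ on $D^I$. The
corresponding part of $D^{\psi=0}$ is
$\bigoplus_{i\in(\Z/2^m)^*}(1+\pi)^i\varphi^m(D^I)$, and $\Gamma$ permutes the
summands transitively. So on the annulus
$$
  \cW_m=\{\chi:|\chi(\gamma_m)-1|\in I\},
$$
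the bundle $\cG(D)$ is the pull-back of $D^I_m$ by
$\chi\mapsto\chi(\gamma_m)-1$.

\emph{Approximate trivialisations.}
Choose generators $x_i$ of $D^I$ and linear forms $l_i:D^I\to\O_I$ with
$x=\sum l_i(x)x_i$ for all $x$. Put
$$
  j_m(x)=\sum\nolimits_i l_i(x)(\vartheta_m)\,x_i .
$$
The maps $j_m:D^I\to D^I_m$ are $\O_I$-linear and tend to the identity, so
they are isomorphisms for large $m$. The same holds on each of the two
boundary circles. Any two sequences with these properties differ by
$\O_I$-linear automorphisms that tend to 1.

Using the $j_m$ for $D$ and $D'$, we pull back $\alpha$ to an isomorphism
$\det\cG(D)\to\det\cG(D')$ over $\cW_m$. This is a trivialisation $a_m$ of the
line bundle $\cL=\mathcal Hom(\cL(D),\cL(D'))$ over $\Sp\cA\times\cW_m$. Other
choices change $a_m$ by units that tend uniformly to 1.

We claim that $a_m/a_{m+1}\to1$ uniformly on the circle
$\cW_m\cap\cW_{m+1}$. Write $D^-$ and $D^+$ for $D$ on the circles $|\pi|=r$
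and $|\pi|=r^{1/2}$. Then $D^+=\varphi(D^-)\oplus(1+\pi)\varphi(D^-)$. Define
$$
  j_m'\bigl(\varphi x+(1+\pi)\varphi y\bigr)
   =\varphi(j_{m+1}x)+(1+\vartheta_m)\varphi(j_{m+1}y).
$$
Since $(1+\vartheta_m)^2\varphi=\varphi(1+\vartheta_{m+1})$, these maps carry
$\pi$ to $\vartheta_m$, and they tend to the identity. So they may be used in
place of $j_m$ on $D^+$. As $\alpha$ commutes with $\varphi$, the resulting
trivialisation is exactly $a_{m+1}$. This proves the claim.

\emph{Passing to $z=0$.}
A trivialisation $a$ of $\cL$ on a closed annulus or circle around $0$ gives a
trivialisation $[a]$ at $z=0$, as follows. Use $a$ to glue $\cL$ on the inner
disc to the trivial bundle on the outer disc of $\mathbb P^1$. After a twist
by a multiple of $\infty$, trivialised near $\infty$ by a power of $z$, the
resulting bundle has degree 0 on the fibres. It is therefore pulled back from
$\cA$, and we transport the basis at $\infty$ to $0$.

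The operation $a\mapsto[a]$ is multiplicative, and is unchanged when the
annulus is shrunk. If $a$ extends to a trivialisation on the inner disc, then
$[a]=a(0)$. A unit $u$ with $|u-1|<1$ factors at each point of $\Sp\cA$ as
$c\,u_+(z)\,u_-(1/z)$, with $u_\pm(0)=1$ and $|c-1|\le|u-1|$. Then
$[ua]=c[a]$.

It follows that $[a_m]/[a_{m+1}]\to1$ in $\cA$. So $e(\alpha)=\lim[a_m]$
exists and does not depend on the choices. The stated properties follow by
choosing the $j_m$ compatibly. For $\alpha=\det f$, transport $j_m$ by $f$;
then $a_m$ extends to all of $\cW$.
\end{proof}

Write $\alpha^*:\det D^*\to\det D'^*$ for the isomorphism induced by the
inverse transpose of $\alpha$.

\begin{lemma}\label{lemdual}
Up to sign, $e(\alpha)\otimes e(\alpha^*)$ respects the duality
trivialisations of $\Det(D)\otimes\Det(D^*)$ and $\Det(D')\otimes\Det(D'^*)$.
\end{lemma}

\begin{proof}
The discrepancy is a unit of $\cA$. It does not change when $\alpha$ is
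rescaled, so it is independent of $\alpha$. Let $\nu(D)$ be its square for
$D'=\det D\oplus\cR^{\rk D-1}$. This is an analytic function in families and
depends only on the isomorphism class. It suffices to show that $\nu=1$ over
fields.

For characters $\delta_1,\delta_2$ of $\Q_2^*$, put
$c(\delta_1,\delta_2)=\nu(\cR(\delta_1)\oplus\cR(\delta_2))$. Then
$c(1,\delta)=1$ and
$$
  \nu(D_1\oplus D_2)=\nu(D_1)\,\nu(D_2)\,c(\det D_1,\det D_2).
$$
An extension of $D_2$ by $D_1$ has the same $\nu$ as the direct sum. To see
this, scale the extension class. This gives a family over the affine line
whose fibres away from $0$ are all isomorphic.

We show that $c=1$. Let $\delta_1,\delta_2$ be locally constant, and put
$N=\cR(\delta_1)\oplus\cR(\delta_2)$. As $\Fil$ runs over the lines in
$D_{\rm dR}(N)$, the modules $N_j(\Fil)$ form a family over $\mathbb P^1$. So
$\nu$ is constant on it. Taking the two coordinate lines gives
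$$
  c(\delta_1x^j,\delta_2)=c(\delta_1,\delta_2x^j)\qquad(j\ge0),
$$
where $x$ is the identity character of $\Q_2^*$.

Now $c(\delta_1\delta,\delta_2)/c(\delta_1,\delta_2\delta)$ is a unit on the
space of all triples $(\delta_1,\delta_2,\delta)$. Each component of this
space is the product of $\mathbb G_m^3$ and an open polydisc. On it, a unit is
a monomial in $\delta_1(2),\delta_2(2),\delta(2)$ times a function on the
polydisc of constant absolute value. Our unit equals 1 when the $\delta_i$ are
locally constant and $\delta=x^j$. Comparing absolute values shows that the
monomial is trivial. The remaining function is bounded, and equals 1 on a
product of three infinite sets. By Weierstrass preparation it is identically
1. Taking $\delta_1=1$, we get $c(\delta,\delta_2)=c(1,\delta\delta_2)=1$.

So $\nu$ is multiplicative in exact sequences, and equals 1 on trianguline
modules. In particular it equals 1 on crystalline representations. These are
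Zariski dense in the rigid generic fibre of the framed deformation ring of any
mod 2 representation of $G_{\Q_2}$, by B\"ockle, Iyengar and Pa\v sk\=unas
\cite{BIP}. Hence $\nu=1$ on all \'etale modules.

The unramified twists of an \'etale module form a family over $\mathbb G_m$,
and $\nu=1$ on the unit circle. So $\nu=1$ on all of them. Finally, by
Kedlaya's slope filtration theorem \cite{Ked}, every $D$ is a successive
extension of such twists.
\end{proof}

\begin{proof}[Proof of Proposition \ref{omega}]
Let $D$ have rank $2m$. Put $D_0=\Hyp(\cR^m)$, and fix a basis $b_0$ of
$\Det(D_0)$ once and for all. The Pfaffians of the two symplectic forms give
an isomorphism $\alpha:\det D_0\to\det D$. Put
$$
  b=e(\alpha)b_0\in\Det(D)=(\det H^1(D))^{-1},\qquad
  \omega(D,\Lambda)=b(o(\Lambda)).
$$
Property (1) is clear. Under $D\iso D^*$ and $D_0\iso D_0^*$, the map
$\alpha^*$ corresponds to $\pm\alpha$. By Lemma \ref{lemdual}, the duality
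pairing of $b$ with itself is, up to sign, that of $b_0$ with itself. Since
$o(\Lambda)$ has discriminant $\pm1$, the number $\omega^4$ depends only on
$m$. In the situation of (2), $\omega$ is thus an analytic function with
finitely many values on a connected space, so it is constant.
\end{proof}

\end{document}
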